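\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Uniqueness of ancient ovals without noncollapsing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that a compact embedded mean-convex ancient mean curvature flow in $\R^{n+1}$ that sweeps out all of space is a round sphere or an ancient oval. We assume neither convexity, nor noncollapsing, nor anything about the tangent flow at $-\infty$. For $\mathrm{SO}(k)\times \mathrm{SO}(n+1-k)$-symmetric flows with $2\leq k\leq n-1$ we also remove the assumption that the flow sweeps out space, so that the uniqueness theorem of Du-Haslhofer holds for all compact embedded mean-convex flows. For noncompact flows, we show that sweeping out space forces noncollapsing if and only if $n\leq 6$.
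\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{mean-convex ancient flow} in $\R^{n+1}$, where $n\geq 2$, is a family of closed domains $K_t$, $t\leq 0$, whose nonempty boundaries $M_t$ move by mean curvature flow with $H>0$ and trace out a smooth properly embedded hypersurface in spacetime. We do not assume any curvature bound. The flow is \emph{compact} if the $K_t$ are compact, and \emph{entire} if the swept region
\[
\Omega=\bigcup_{t\leq 0}K_t
\]
is all of $\R^{n+1}$. It is \emph{noncollapsed} if, for some $\alpha>0$, every $p\in M_t$ is touched from both sides by balls of radius $\alpha/H(p)$. Noncollapsed ancient flows are convex and entire \cite{HK}. The compact ones, other than round spheres, are called \emph{ancient ovals}.

Ancient ovals were constructed by White \cite{W_nature} and Haslhofer-Hershkovits \cite{HH}. After Angenent-Daskalopoulos-Sesum \cite{ADS} had classified the two-convex ones, Du-Haslhofer \cite{DH} constructed families with less symmetry and proved:

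\begin{theorem}[Du-Haslhofer]\label{thm_DH}
Let $2\leq k\leq n-1$. Up to time-shift and parabolic dilation, an $\mathrm{SO}(k)\times \mathrm{SO}(n+1-k)$-symmetric ancient oval is one of the two ovals from \cite{HH}, whose long directions span $\R^k$ and $\R^{n+1-k}$, respectively.
\end{theorem}

The symmetry assumption has since been removed. Ovals in $\R^4$ were classified in \cite{CDDHS}, and the strongest result to date is the following one from \cite{BL}, see also \cite{CDZ}:

\begin{theorem}[Bamler-Lai]\label{thm_BL}
If the tangent flow at $-\infty$ of an ancient flow is a round shrinking $\R^k\times S^{n-k}$ of multiplicity one, $0\leq k<n$, then the flow is noncollapsed and convex. Up to a Euclidean factor, it is a round sphere, one of the ovals from \cite{W_nature,HH,DH}, the bowl, or a flying wing translator.
\end{theorem}

It suffices here that one tangent flow at $-\infty$ is such a cylinder, since it is then the only one \cite{CIM,CM}.

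These results assume noncollapsing or cylindrical asymptotics. For \emph{convex} flows both assumptions are well understood: by Wang's dichotomy \cite{Wang} a convex ancient flow is either entire or confined to a slab, and the entire ones are noncollapsed \cite{BN,BLL}. Mean-convexity is much weaker. For example, there are noncompact mean-convex ancient flows that come out of unstable minimal hypersurfaces \cite{MP}. The closest earlier results concern translators. Spruck-Xiao \cite{SX} proved that mean-convex translators in $\R^3$ are convex, and the recent preprint \cite{Tr} proves that entire translating graphs are convex for $n\leq 7$. The latter fails for $n\geq 8$ by D\'avila-del Pino-Wei \cite{DPW}.

In the present paper, we treat flows that are not solitons. First, we remove the noncollapsing assumption from Theorem \ref{thm_DH}:

\begin{theorem}[uniqueness without noncollapsing]\label{thm_sym}
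Let $2\leq k\leq n-1$. Up to time-shift and parabolic dilation, every $\mathrm{SO}(k)\times \mathrm{SO}(n+1-k)$-symmetric compact mean-convex ancient flow is the round sphere or one of the two ovals from \cite{HH}.
\end{theorem}

The range of $k$ is optimal, since for $k=1$ and $k=n$ there is the ancient pancake \cite{BLT}. Without any symmetry, we prove:

\begin{theorem}[entire flows]\label{thm_entire}
Let $M_t$ be a mean-convex ancient flow that is compact, or let $n\leq 6$. Then $M_t$ is entire if and only if it is noncollapsed. In particular, in every dimension the compact entire mean-convex ancient flows are exactly the round spheres and the ancient ovals.
\end{theorem}

Thus all these flows appear in the list of Theorem \ref{thm_BL}. For noncompact flows the dimension bound is sharp, and it is one lower than for translators:

\begin{theorem}[nonconvex entire flows]\label{thm_example}
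For every $n\geq 7$ there is a noncompact entire mean-convex ancient flow in $\R^{n+1}$ that is not convex. For $n=7$ its tangent flow at $-\infty$ is the Simons cone with multiplicity one.
\end{theorem}

The existence of nonstationary ancient flows asymptotic to quadratic cones was expected by Park \cite{Park}, who proved rigidity for mean-convex flows on one side of such a cone in $\R^{n+1}$, $n\geq 9$. Our example crosses the cone.

We deduce Theorem \ref{thm_entire} from an extension of Wang's dichotomy. We call a mean-convex ancient flow \emph{outward minimizing} if
\begin{equation}\label{eq_om}
\int_{M_t}\phi\leq \int_{\R^{n+1}\setminus K_t}|\nabla\phi|
\end{equation}
for all $t$ and all compactly supported Lipschitz functions $\phi\geq 0$. Entire flows and convex flows have this property.

\begin{theorem}[dichotomy]\label{thm_dich}
Let $M_t$ be an outward minimizing mean-convex ancient flow that is compact, or let $n\leq 6$. Then either $M_t$ is noncollapsed, or $\Omega$ is the region between two parallel hyperplanes.
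\end{theorem}

We do not classify the flows in the second alternative, and we do not claim that they are convex.\\

Our strategy is as follows. By Theorem \ref{thm_BL}, the task is to understand the tangent flows at $-\infty$, which we call \emph{blowdowns}. In Section \ref{sec_limits}, we show that they are cylinders, or static minimal cones of multiplicity at most two. This follows the scheme of White \cite{W_size}, from whom we take one-sided minimization, the idea of a sheeting theorem, and the principle that holes in thin regions expand quickly. White's statements concern blowups of a fixed compact flow, so we give proofs in our setting.

The main difficulty is that a flow could fill space while its thickness grows much more slowly than $\sqrt{|t|}$. We exclude this in Section \ref{sec_mult}. As in \cite{W_size,BK}, the distance between two nearby sheets almost solves a linear equation. Over a hyperplane, we show that the sheets persist out to radius $|t|^{2/3}$. This gives $H\leq C|t|^{-5/4}$ near the origin, so the thickness stays bounded. Over a nonflat cone, the thickness at radius $R$ decays faster than $1/R$. An edge would then come in from infinity in finite time, which is impossible for a compact ancient flow.

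In Section \ref{sec_sym}, we prove that symmetric compact flows are outward minimizing, by analyzing the minimal hypersurfaces that could bound $\Omega$. Finally, in Section \ref{sec_example}, we construct a flow that moves slowly through the minimal foliation of one side of the Simons cone. This mechanism goes back to Vel\'azquez \cite{Vel}, who used it forward in time.

\section{Limits of outward minimizing flows}\label{sec_limits}

The aim of this section is to describe all blowdowns. We write $|\cdot|$ for $n$-dimensional area, $\vol$ for volume, $\omega_n$ for the area of the unit $n$-disc, and $d_E$ for the distance function of a set $E$. Closed sets converge in the local Hausdorff sense. We freely translate and rescale flows, and pass to subsequences.

\subsection{Basic estimates}
Since $H>0$, we have $K_t\subset\inter K_s$ for $s<t$, and the $M_t$ foliate $\Omega\setminus\inter K_0$. Their outward normals form a vector field $\nu$ with $\Div\nu=H$. By the coarea formula,
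\begin{equation}\label{eq_coarea}
\int_a^b\int_{M_t}\phi H\,dt=\int_{K_a\setminus K_b}\phi .
\end{equation}
The divergence theorem for $\phi\nu$ on $\Omega\setminus K_t$ shows that
\begin{equation}\label{eq_cal}
\text{inequality \eqref{eq_om} holds whenever } \spt\phi\subset\Omega .
\end{equation}
Hence entire flows are outward minimizing. For convex flows one uses $\nabla d_{K_t}$ instead of $\nu$. Combining \eqref{eq_om} and \eqref{eq_coarea} with $\frac{d}{dt}\int_{M_t}\phi=-\int_{M_t}(\phi H^2+H\langle\nabla\phi,\nu\rangle)$, we see that outward minimizing flows satisfy
\begin{equation}\label{eq_area}
|M_t\cap B_r(x)|+\int_{-\infty}^0\int_{M_s\cap B_r(x)}H^2\,ds\leq C(n)r^n .
\end{equation}
For compact flows, comparison with shrinking spheres gives
\begin{equation}\label{eq_inradius}
B_r(x)\subset K_t\quad\Longrightarrow\quad r^2\leq 2n|t|+(\operatorname{diam}K_0)^2 .
\end{equation}

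Flows with local area bounds subconverge to integral Brakke flows \cite{Ilmanen}. By the local regularity theorem \cite{W_reg}, the convergence is smooth near points where the limit has density one. By Huisken's monotonicity formula, if the area measures of $M^j_t$ converge to a fixed measure $\mu$ for all $t\leq 0$, then $M_0^j\to\spt\mu$.

\subsection{Static limits}

\begin{definition}[static limit]
A \emph{static limit} is a pair $(V,K)$ of a stationary integral varifold and a closed set, for which there are outward minimizing mean-convex ancient flows with $M^j_t\to V$ for all $t\leq 0$ and $K_0^j\to K$.
\end{definition}

By a diagonal argument, this class is compact and invariant under translation and scaling. We will use Wickramasekera's theorem \cite{Wic}: Consider stationary integral $n$-varifolds in $\R^{n+1}$ that satisfy $\int|A|^2f^2\leq\int|\nabla f|^2$ on the regular part, and that have no tangent cone supported on three or more half-hyperplanes with common boundary. Then their singular sets have dimension at most $n-7$, and are empty for $n\leq 6$. Moreover, varifold convergence in this class is smooth away from the singular set of the limit.

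\begin{lemma}[static limits]\label{lem_static}
For every static limit $(V,K)$ we have:
\begin{enumerate}[(a)]
\item $\spt V=\partial K$, and the multiplicity at a regular point equals the number of sides that do not belong to $K$.
\item $V$ satisfies the hypotheses of Wickramasekera's theorem.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $M_0^j\to\spt V$, we have $\partial K\subset\spt V\subset K$ and $1_{K_0^j}\to 1_K$ in $L^1_{\mathrm{loc}}$. So \eqref{eq_om} passes to the limit, and gives
\begin{equation}\label{eq_omlim}
\|V\|(W)\leq|\partial W\setminus\inter K|
\end{equation}
for bounded open sets $W$ with piecewise smooth boundary. In particular, $\spt V=\partial K$. At a regular point with multiplicity $\theta$ and with $m\in\{1,2\}$ sides outside of $K$, thin boxes $W$ give $\theta\leq m$. If $\theta=1$, the convergence is smooth, and so $m=1$. This proves (a).

Next, let $f\geq 0$ have compact support in a component of $\reg V$, and let $W$ be swept out by the normal segments of length $\eps f$ to both sides. By (a) and \eqref{eq_omlim}, $\theta|\{f>0\}|$ is at most the total area of those $\theta$ normal graphs of $\pm\eps f$ that lie outside of $K$. Expanding in $\eps$ gives the stability inequality for $f\geq 0$, and hence for all $f$.

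Finally, suppose that a tangent cone is supported on $\R^{n-1}$ times three or more rays. It is part of a static limit $(V',K')$. By stationarity all sectors between the rays have angles less than $\pi$. Let $\alpha_1,\dots,\alpha_m$ be the angles of the sectors outside of $K'$. By (a) we have $m\geq 1$, and the multiplicities add up to $2m$. Let $W$ be the product of $(-R,R)^{n-1}$ and the polygon with vertices at distance $1$ along the rays. For $R\to\infty$, inequality \eqref{eq_omlim} gives $2m\leq\sum_i 2\sin(\alpha_i/2)$, which is absurd.
\end{proof}

In the rest of this section, a \emph{slab} is a set $S=\{y:\langle y,e\rangle\in I\}$, where $|e|=1$ and $I$ is a closed interval, possibly empty, degenerate or unbounded. A closed set $K$ is \emph{$\eps$-flat at $(x,r)$} if for some slab $S$ we have
\[
|\min(d_K,r)-\min(d_S,r)|\leq\eps r\quad\text{on }B_r(x).
\]

\begin{lemma}[rigidity of slabs]\label{lem_bern}
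There is $\eps_0=\eps_0(n)\in(0,10^{-3})$ such that, if $(V,K)$ is a static limit and $K$ is $\eps_0$-flat at $(0,r)$ for all large $r$, then $K$ is a slab.
\end{lemma}

\begin{proof}
By compactness and Lemma \ref{lem_static}, for small $\eps_0$, being $\eps_0$-flat at $(0,r)$ implies that $V$ is regular with $|A|\leq 1/r$ in $B_{r/2}$. Hence $V$ consists of finitely many parallel hyperplanes. If $K$ has $a$ complementary components between two of them, and $b$ that are halfspaces, then the total multiplicity is $2a+b$. Applying \eqref{eq_omlim} to long boxes gives $2a+b\leq b$. So $a=0$, and $K$ is a slab.
\end{proof}

\subsection{Sheeting}

\begin{proposition}[{sheeting, c.f. \cite{W_size}}]\label{prop_sheet}
Suppose that outward minimizing mean-convex ancient flows $M^j_t$ converge for all $t<b$ to a static hyperplane $P$ with multiplicity two. Then, on compact subsets of $\R^{n+1}\times(-\infty,b)$, the domain $K_t^j$ is eventually the region between two graphs over $P$ that converge smoothly to zero.
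\end{proposition}

\begin{proof}
We may assume that $b>3$ and $P=\{x_{n+1}=0\}$, and work near the origin of spacetime. By Lemma \ref{lem_static} and nestedness, $K^j_t\to P$ uniformly for $t\in[-1,3]$. Throughout the proof $j$ is large.

\begin{claim}[good times]\label{cl_good}
For every $x\in B_3$, each of the intervals $[1,2]$ and $[2,3]$ contains a time $t$ such that $K_t^j$ is $\eps_0$-flat at $(x,r)$ for all $r\leq 100$.
\end{claim}

\begin{proof}
Suppose that this fails for points $x_j$ and an interval $I$. Choose $\delta_j\to 0$ so slowly that the flatness holds for all $t\in I$ and $r\in[\delta_j^2,100]$. By \eqref{eq_area} and Fubini, for each dyadic $s\leq\delta_j$ the set of $t\in I$ with
\[
\int_{t-s^2}^t\int_{M^j_\tau\cap B_s(x_j)}H^2\,d\tau>\delta_js^n
\]
has measure at most $Cs^2/\delta_j$. These measures add up to at most $C\delta_j$, so we can pick $t_j\in I$ outside of all these sets. Let $r_j\in(0,\delta_j^2]$ be the supremum of the radii $r\leq 100$ for which $K^j_{t_j}$ is not $\eps_0$-flat at $(x_j,r)$, and rescale by $r_j^{-1}$ around $(x_j,t_j)$. Then $\iint H^2\to 0$ on bounded subsets of $\{t\leq 0\}$, so we obtain a static limit. It is $\eps_0$-flat at $(0,r)$ for all $r>1$, and hence a slab by Lemma \ref{lem_bern}. Thus $K_{t_j}^j$ is $\eps_0$-flat at $(x_j,r)$ for all $r\in[r_j/2,r_j]$, a contradiction.
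\end{proof}

Let $K=K_t^j$ with $t\in[1,3]$. An \emph{escape curve} from $x\in B_3$ is a $1$-Lipschitz curve $c:[0,1]\to\R^{n+1}$ with $c(0)=x$ and $d_K(c(s))\geq s/2$. Its endpoint satisfies $|x_{n+1}|\geq 1/3$, and we call it \emph{upper} or \emph{lower} according to the sign.

\begin{claim}[escape curves]\label{cl_escape}
If $x\in B_3\setminus K$ and $K$ is $\eps_0$-flat at $(x,r)$ for all $r\leq 100$, then there is an escape curve from $x$, but there cannot be both an upper and a lower one.
\end{claim}

\begin{proof}
Suppose that $c$ has been constructed on $[0,s]$, where $0\leq s<1$, and that $y=c(s)$ satisfies $d:=d_K(y)\geq\frac34s$ and $d>0$. Let $S$ be the slab given by flatness at $(x,10d)$, and continue from $y$ for length $d$ in the direction $e=\nabla d_S(y)$. Then $d_K(y+\sigma e)\geq 0.98\,d+\sigma$ for $0\leq\sigma\leq d$. This is at least $\frac12(s+\sigma)$, and at least $\frac34(s+d)$ for $\sigma=d$. After finitely many steps we obtain an escape curve.

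Now suppose that $c^\pm$ are an upper and a lower escape curve. Let $f(s)$ be the minimum of $d_K/s$ on the segment from $c^-(s)$ to $c^+(s)$, and let $S$ be the slab given by flatness at $(x,2s)$. If the segment meets $S$, then $f(s)\leq 2\eps_0$. Otherwise $d_S$ is affine on the segment, or infinite, and so $f(s)\geq\frac12-4\eps_0$. Since $f$ is continuous and $f(s)\to\infty$ as $s\to 0$, we get $f(1)\geq\frac12-4\eps_0$. But for $s=1$ the segment crosses $P$, which is close to $K$. This is a contradiction.
\end{proof}

Let $U^\pm$ be the components of $B_3\setminus K_1^j$ that contain $\pm2e_{n+1}$. We claim that $U^+\neq U^-$. If not, join $\pm 2e_{n+1}$ by a path $\gamma$ in $B_3\setminus K_1^j$. Let $\gamma^\pm$ be the sets of points of $\gamma$ that have an upper, respectively lower, escape curve for $K_2^j$. They are closed and nonempty. Escape curves remain escape curves at later times, so the two claims, applied in $[1,2]$, show that $\gamma=\gamma^+\cup\gamma^-$. Hence there is a point in $\gamma^+\cap\gamma^-$. This contradicts the two claims applied in $[2,3]$.

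For $-1\leq t<1$ the hypersurface $M_t^j$ is disjoint from $K_1^j$. So its parts in $U^+$, in $U^-$, and in the rest of $B_3$ are three separate smooth proper flows in $B_3$. Each of the first two meets every vertical line through $P\cap B_2$. Since the total multiplicity is two, these two converge to $P$ with multiplicity one in $B_2$, and the third converges to zero. The local regularity theorem and the monotonicity formula now yield the assertion.
\end{proof}

\subsection{Blowdowns}
Let $M^j_t=R_j^{-1}M_{R_j^2t}$ with $R_j\to\infty$. By the monotonicity formula, these flows subconverge for $t<0$ to a flow $\sqrt{|t|}\,V$, where $V$ is an integral varifold with $\vec H=-x^\perp/2$. Its Gaussian area is the same for all blowdowns, and bounds all Gaussian density ratios of $M_t$.

We use the following results of Zhu \cite{Zhu1,Zhu2}. Let $V$ be such a shrinker, with finite entropy, connected support, two-sided regular part, and $\mathcal H^{n-1}(\sing V)=0$. Then:
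\begin{enumerate}
\item[(Z1)] $\reg V$ is connected. If $H\geq 0$ on $\reg V$, then $V$ is a stationary cone or $\spt V$ is a round $\R^k\times S^{n-k}$.
\item[(Z2)] If $V$ is a nonflat cone, then the supremum of $\int(|A|^2\phi^2-|\nabla\phi|^2)$, over $\phi$ with compact support in the regular part of the link and $\int\phi^2=1$, is at least $n-1$.
\end{enumerate}

\begin{proposition}[blowdowns]\label{prop_blowdown}
Every blowdown of an outward minimizing mean-convex ancient flow is either a round $\R^k\times S^{n-k}$ with $k<n$ and multiplicity one, or a static minimal cone $\Sigma$ with $\dim\sing\Sigma\leq n-7$. In the second case the convergence is smooth on $\reg\Sigma\times(-\infty,0)$, with one or two sheets. If the flow is compact or $n\leq 6$, then there are two sheets and $K_t^j\to\Sigma$.
\end{proposition}

\begin{proof}
A tangent cone of $V$ at $x$, viewed as a static flow, is a tangent flow of the blowdown at $(x,-1)$. So it is a static limit. By Lemma \ref{lem_static} it is a hyperplane, unless its spine has dimension at most $n-7$. By the stratification theorem \cite{W_strat}, outside of a set of dimension at most $n-7$ some tangent cone is a hyperplane. Its multiplicity is one or two.

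In the first case, the convergence near $(x,-1)$ is smooth and $H\geq 0$. In the second case, Proposition \ref{prop_sheet} and a diagonal argument show that in a fixed neighborhood of $(x,-1)$ the flows $M_t^j$ consist of two graphs with uniform estimates. Their limits are ordered and touch at $(x,-1)$, so they agree for $t\leq-1$ by the strong maximum principle. Since they move in opposite directions, they have $H=0$.

Thus $\dim\sing V\leq n-7$. The complement of $\sing V$ is simply connected, so $\reg V$ is two-sided, and we can orient it so that $H\geq 0$. By (Z1) each component of $\spt V$ is a minimal cone or a shrinking cylinder. Any two of these intersect, so there is only one component. A cylinder with $k<n$ has $H>0$, and hence multiplicity one.

Now let $V$ be a cone $\Sigma$. If the flow is compact, then the limit of $K_t^j$ contains no component of $\R^{n+1}\setminus\Sigma$, by \eqref{eq_inradius}. So it equals $\Sigma$, and the multiplicity is two by Lemma \ref{lem_static}. If $n\leq 6$, then $\Sigma$ is a hyperplane. With multiplicity one, the monotonicity formula would force $M_t$ to be flat, contradicting $H>0$. This proves the proposition.
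\end{proof}

\section{Blowdowns of higher multiplicity}\label{sec_mult}

In this section, we analyze the two-sheeted blowdowns and prove Theorem \ref{thm_dich}. We will twice use the following consequence of Allard's compactness theorem and the constancy theorem \cite{Simon}. Suppose that hypersurfaces in an open set $U$ have bounded area, satisfy $\int|H|\to 0$, and accumulate only on a connected smooth hypersurface of $U$. Then they subconverge to an integer multiple of it. We refer to this as \emph{constancy}.

\subsection{Hyperplanes}

\begin{proposition}[bounded thickness]\label{prop_plane}
If all blowdowns of an outward minimizing mean-convex ancient flow are hyperplanes of multiplicity two, then $\Omega$ is the region between two parallel hyperplanes.
\end{proposition}

\begin{proof}
We may assume that $0\in\inter K_0$. By Proposition \ref{prop_sheet}, for large $R$ the set $E_R:=K_{-R^2}$ is given in $B_{4R}$, in suitable coordinates, as the region between two graphs $h^-<h^+$ with $|Dh^\pm|+R|D^2h^\pm|=o(1)$.

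\begin{claim}[slow growth]\label{cl_slow}
For large $R$ we have $h^+-h^-\leq R^{1/100}$ there.
\end{claim}

\begin{proof}
Along a blowdown sequence, let $v_j$ be the difference of the two graph functions, normalized by $v_j(0,-1)=1$. It is positive and decreasing in time, and solves a linear equation that converges to the heat equation. By the Harnack inequality and the monotonicity in time, $v_j$ subconverges to a positive solution $v$ of the heat equation on $\R^n\times(-\infty,0)$ with $v_t\leq 0$. The Li-Yau inequality \cite{LY} gives $vv_t\geq|\nabla v|^2$, so $v\equiv 1$. Hence $w(R):=R^{-n}\vol(E_R\cap B_R)$ satisfies $w(2R)/w(R)\to 1$ and $h^+-h^-\leq Cw(R)$. This implies the claim.
\end{proof}

\begin{claim}[persistence]\label{cl_persist}
For $t\ll 0$, at all points of $M_t$ with $|x|\leq|t|^{2/3}$ we have
\[
|A|^2\leq\frac{1}{2|t|}\qquad\text{and}\qquad H\leq C|t|^{-1+1/150}.
\]
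\end{claim}

\begin{proof}
Consider any sequence of such points $(x,t)$ with $t\to-\infty$, and set $r=|t|^{1/2}$ and $R=|t|^{2/3}$. Recall that $K_s\subset E_R$ for $s\geq-R^2$. By Claim \ref{cl_slow}, for fixed $L$ and $y\in E_R\cap B_{2R}$, the set $E_R\cap B_{Lr}(y)$ lies within distance $o(r)$ of a hyperplane through $y$, and has volume at most $C_Lr^nR^{1/100}$.

Choose points $0=y_0,\dots,y_N=x$ in $E_R\cap B_{2R}$ with $|y_{i+1}-y_i|\leq r$ and $N\leq CR/r$. By \eqref{eq_coarea},
\[
\int_{-r^2/2}^{-r^2/4}\sum_{i=0}^Nr^{1-n}\int_{M_s\cap B_{4r}(y_i)}H\,ds\leq CR^{1+1/100}=o(r^2).
\]
So there is a time $s\in[-r^2/2,-r^2/4]$ at which the sum is $o(1)$. The inequality
\[
|M_s\cap B_r(y_i)|\geq\tfrac12\omega_nr^n
\]
holds for $i=0$, since the blowdowns are hyperplanes. By constancy in $B_{4r}(y_i)$ it passes from $i$ to $i+1$. In particular, $M_s$ meets $B_r(x)$.

Now rescale by $r^{-1}$ around $(x,0)$. The limit is a Brakke flow supported in a hyperplane. By the above and the monotonicity formula, it is nonzero at all times before $-1/2$. Its mean curvature is perpendicular to the hyperplane \cite{Brakke}, so almost every time slice is stationary, and has a constant integer multiplicity. This multiplicity is nonincreasing in time, and at most two by \eqref{eq_om}. It cannot be one on a time interval, since then the convergence would be smooth and the domains would converge to a halfspace. So it is two before time $-1/2$, and Proposition \ref{prop_sheet} applies.

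Thus, in $B_r(x)\times[2t,t]$ the flow consists of two graphs with $|A|=o(1/r)$. Their difference is at most $CR^{1/100}$. By interior estimates for its linear equation, its time derivative at $(x,t)$ is at most $CR^{1/100}/r^2$ in absolute value. The two sheets move towards each other, so this also bounds $H$. This proves the claim.
\end{proof}

We now consider the function
\[
\Psi=|t|^{-5/4}\left(4n+\frac{|x|^2}{|t|}\right).
\]
Since $(\partial_t-\Delta)|x|^2=-2n$ along the flow, we have $(\partial_t-\Delta)\Psi\geq\Psi/(2|t|)$. By Claim \ref{cl_persist}, for $t\ll0$ both $\Psi$ and $|t|^{-1/2}$ are therefore supersolutions of the equation $(\partial_t-\Delta)H=|A|^2H$ in the region $|x|\leq|t|^{2/3}$. On its lateral boundary we have $\Psi\geq|t|^{-11/12}\geq H$. Moreover, given $\eps>0$, we have $H\leq\eps|t|^{-1/2}$ in this region at all sufficiently early times. The maximum principle gives $H\leq\Psi+\eps|t|^{-1/2}$. Letting $\eps\to 0$, we obtain
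\[
H\leq C|t|^{-5/4}\qquad\text{on }M_t\cap B_{\sqrt{|t|}}\text{ for }t\ll 0.
\]
This bound is integrable in time. Hence both sheets of $M_t\cap B_{\sqrt{|t|}}$ stay at bounded distance from the origin as $t\to-\infty$. Their curvature tends to zero, so they subconverge to two hyperplanes. These do not cross, and $K_t$ increases to the region between them. This proves the proposition.
\end{proof}

\subsection{Nonflat cones}
The next result does not use \eqref{eq_om}, which will be important in Section \ref{sec_sym}.

\begin{proposition}[no thin cones]\label{prop_cone}
There is no compact mean-convex ancient flow with $|M_t\cap B_R|\leq CR^n$ for all $t$ and $R$, such that every blowdown sequence has a subsequence with the following properties. The domains $K_t^j$ converge to a static nonflat minimal cone $\Sigma$ with $\dim\sing\Sigma<n-1$, and $M_t^j$ converges smoothly, with finitely many sheets, on $\reg\Sigma\times(-\infty,0)$.
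\end{proposition}

We start with a decay estimate for such cones. Note that $\reg\Sigma$ is two-sided and connected.

\begin{lemma}[decay]\label{lem_decay}
There is $\kappa=\kappa(\Sigma)>1$ such that every solution $v\geq 0$ of $v_t=\Delta v+|A|^2v$ on $\reg\Sigma\times(-\infty,0)$ satisfies
\[
\sup_{y\in Z}v(\lambda y,-\lambda^2)\leq C(v,Z)\,\lambda^{1-2\kappa}
\]
for all compact $Z\subset\reg\Sigma$ and all $\lambda\geq 2$.
\end{lemma}

\begin{proof}
The function $\tilde v(y,\tau)=e^{\tau/2}v(e^{-\tau/2}y,-e^{-\tau})$ solves $\tilde v_\tau=L\tilde v$, where
\[
L=\Delta-\tfrac12\langle y,\nabla\rangle+|A|^2+\tfrac12 .
\]
By (Z2) there is a normalized $\phi$ on the link with $\mu:=\int(|A|^2\phi^2-|\nabla\phi|^2)>n-2$. On functions $g(r)\phi$, the quadratic form of $L-1$ in the Gaussian $L^2$-space is
\[
\int_0^\infty\left(-g'^2+\frac{\mu}{r^2}g^2-\frac12g^2\right)r^{n-1}e^{-r^2/4}\,dr .
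\]
For $n\geq 5$ and $g=1/r$ this equals $(\mu-n+3)\int_0^\infty r^{n-5}e^{-r^2/4}\,dr>0$, and it stays positive after cutting off. For $n\leq 4$ we have $\mu>(n-2)^2/4$, so the form is positive for some $g$ supported near $0$, by the sharpness of Hardy's inequality.

Hence there is a smooth domain $D\Subset\reg\Sigma$ with a positive Dirichlet eigenfunction $\psi$, such that $L\psi=\kappa\psi$ with $\kappa>1$. The integral $I(\tau)=\int_D\tilde v\psi e^{-|y|^2/4}$ satisfies $I'\geq\kappa I$, so $I(\tau)\leq I(0)e^{\kappa\tau}$ for $\tau\leq 0$. By the Harnack inequality, $\sup_Z\tilde v(\cdot,\tau)\leq CI(\tau+1)$. Taking $\tau=-2\log\lambda$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_cone}]
Suppose that such a flow exists. There is $\sigma\in(0,\frac13)$ such that for all large $R$ we can fix a point $x_R\in M_{-R^2}$ with $|x_R|=R$ and
\[
|A|\leq(\sigma R)^{-1}\quad\text{on }M_{-R^2}\cap B_{3\sigma R}(x_R).
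\]
Indeed, otherwise some blowdown would have no regular point on the unit sphere. If $x_{\lambda R_j}/R_j\to y_\lambda$ along a blowdown sequence, then in $B_{3\sigma\lambda}(y_\lambda)$ the cone is locally a union of minimal graphs that do not cross. So it is regular there, by the strong maximum principle. We set
\[
w(R)=R^{-n}\vol\big(K_{-R^2}\cap B_{\sigma R}(x_R)\big),
\]
and note that $w(R)=o(R)$. We say that $M_t$ \emph{reaches} $R$ if $|M_t\cap B_{\sigma R}(x_R)|\geq\frac12\omega_n(\sigma R)^n$.

\begin{claim}[change of scale]\label{cl_scale}
There is $N<\infty$ such that for every $R\geq N$ there are a number $R'\geq 2R$ and an open set $U_R$ with the following properties:
\begin{enumerate}[(i)]
\item $R'w(R')\leq\frac12Rw(R)$.
\item $\vol(K_{-R^2}\cap U_R)\leq NR^nw(R)$.
\item If $t\geq-R^2$, $\int_{M_t\cap U_R}H\leq R^{n-1}/N$, and $M_t$ reaches $R$, then $M_t$ reaches $R'$.
\end{enumerate}
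\end{claim}

\begin{proof}
Suppose that this fails for $N=j$ and $R=R_j\geq j$, and let $\Sigma$ be the blowdown along $R_j$. Near compact subsets of $\reg\Sigma$, the domain $K_t^j$ consists of finitely many thin layers. Divide their widths by $w(R_j)/R_j$. The resulting functions are positive and decreasing in time, and have bounded integral near $y_1$ at time $-1$. They solve linear equations that converge to $v_t=\Delta v+|A|^2v$. By the Harnack inequality, their sum subconverges to a solution $v\geq 0$ on $\reg\Sigma\times(-\infty,0)$. Lemma \ref{lem_decay}, with $Z=\{y\in\Sigma:|y|\leq 2,\ \dist(y,\sing\Sigma)\geq\sigma\}$, gives
\[
\limsup_{j\to\infty}\frac{\lambda\,w(\lambda R_j)}{w(R_j)}\leq C\lambda^{2-2\kappa},
\]
with $C$ independent of $\lambda$. Fixing $\lambda$ large, we get (i) for $R'=\lambda R_j$ and large $j$.

Next, choose an open set $U\Subset\R^{n+1}\setminus\sing\Sigma$ that contains the closures of $B_\sigma(y_1)$ and $B_{\sigma\lambda}(y_\lambda)$, such that $\Sigma\cap U$ is connected. Set $U_{R_j}=R_jU$. Then (ii) holds for large $j$, since the normalized widths are locally bounded. If (iii) failed at times $t_j$, then by constancy $R_j^{-1}M_{t_j}\subset K^j_{-1}$ would subconverge in $U$ to a positive integer multiple of $\Sigma$. Since $|\Sigma\cap B_{\sigma\lambda}(y_\lambda)|\geq\omega_n(\sigma\lambda)^n$, the slices $M_{t_j}$ would reach $R'$ after all. So all three properties hold for large $j$, a contradiction.
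\end{proof}

Take $R_0$ large, and set $R_{i+1}=R_i'$. By \eqref{eq_coarea}, (i) and (ii),
\[
\int_{-R_0^2}^{-R_0^2/2}\sum_{i=0}^\infty R_i^{1-n}\int_{M_t\cap U_{R_i}}H\,dt\leq N\sum_{i=0}^\infty R_iw(R_i)\leq 2NR_0w(R_0)=o(R_0^2).
\]
So there is a time $t\in[-R_0^2,-R_0^2/2]$ at which the sum is at most $1/N$. By the convergence to the blowdowns, $M_t$ reaches $R_0$. By (iii) it then reaches every $R_i$. This contradicts the compactness of $M_t$, and proves the proposition.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorems \ref{thm_dich} and \ref{thm_entire}]
If some blowdown is a cylinder or a sphere, then the flow is noncollapsed by Theorem \ref{thm_BL}. Otherwise, by Proposition \ref{prop_blowdown}, all blowdowns are cones of multiplicity two. They all have the same Gaussian area. If it equals two, then they are hyperplanes, and Proposition \ref{prop_plane} applies. If it exceeds two, then they are all nonflat. So $n\geq 7$ and the flow is compact, contradicting Proposition \ref{prop_cone}. This proves Theorem \ref{thm_dich}. Since entire flows are outward minimizing by \eqref{eq_cal}, and noncollapsed flows are entire, Theorem \ref{thm_entire} follows.
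\end{proof}

For a translator with velocity $e$ we have $H^2=\langle e,\nu\rangle^2$, so by \eqref{eq_area} every blowdown is invariant in the direction $e$. For $n=7$, the cones in Proposition \ref{prop_blowdown} then have no singular points. Hence Theorem \ref{thm_dich} also holds for translators in $\R^8$, which recovers the main result of \cite{Tr}.

\section{The symmetric case}\label{sec_sym}

This section is devoted to Theorem \ref{thm_sym}. Let $M_t$ be as in its statement. We may assume that $K_t$ is connected: each component is again such a flow, and once every component is known to be entire, there can only be one.

We describe symmetric hypersurfaces by curves in the open quadrant $Q$, with polar coordinates $|x'|=\rho\cos\varphi$ and $|x''|=\rho\sin\varphi$, where $x=(x',x'')\in\R^k\times\R^{n+1-k}$. The weight $m(\varphi)=\cos^{k-1}\varphi\,\sin^{n-k}\varphi$ has a unique critical point $\varphi_0$ in $(0,\pi/2)$, and $(\log m)''(\varphi_0)=-2(n-1)$. The ray $\{\varphi=\varphi_0\}$ generates a nonflat minimal cone $\Sigma$. Let $\psi$ be the angle from the radial direction to the tangent of a curve, and let a dot denote $\rho$ times the arclength derivative. Then minimal hypersurfaces ($\iota=0$) and shrinkers ($\iota=1$) correspond to solutions of
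\begin{equation}\label{eq_ode}
\dot\rho=\rho\cos\psi,\qquad\dot\varphi=\sin\psi,\qquad\dot\psi=-\Big(n-\frac{\iota\rho^2}{2}\Big)\sin\psi+\frac{m'}{m}\cos\psi .
\end{equation}

\subsection{The boundary of the swept region}
We call maximal solutions with $\iota=0$ \emph{minimal curves}, c.f. \cite{Alencar}. They satisfy
\[
(\rho^nm\cos\psi)^{\cdot}=n\rho^nm,\qquad(m\cos\psi)^{\cdot}=nm\sin^2\psi .
\]
By the first identity, $\rho$ has no local maximum, and the generated hypersurface has area at most $CR^n$ in $B_R$. By the second, if we follow the curve in a direction with $\cos\psi\geq 0$, then $\rho\to\infty$ and $(\varphi,\psi)\to(\varphi_0,0)$. So every minimal curve has an \emph{end}, which is a graph $\varphi=y(\log\rho)$ with $y\to\varphi_0$, $y'\to 0$ and
\[
y''=(1+y'^2)\Big(-ny'+\frac{m'}{m}(y)\Big).
\]

\begin{lemma}[thin channels]\label{lem_channel}
The region $T\subset\R^{n+1}$ between two disjoint ends satisfies $\int_T|x|^{1-n}<\infty$.
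\end{lemma}

\begin{proof}
If $W>0$ is the difference of the two graph functions, then $z=W'/W$ satisfies
\[
z'=-z^2-(n+o(1))z-2(n-1)+o(1).
\]
The polynomial $z^2+nz+2(n-1)$ is positive on $[-2,\infty)$. Hence eventually $z\leq-2-\eps$ for some $\eps>0$. So $W\leq C\rho^{-2-\eps}$, and $\int\rho W\,d\rho<\infty$.
\end{proof}

\begin{proposition}[boundary curves]\label{prop_boundary}
The set $\partial\Omega\cap Q$ is the union of at most two minimal curves. If it is empty, then the flow is outward minimizing. In any case, $|M_t\cap B_R|\leq CR^n$ for all $t$ and $R$.
\end{proposition}

\begin{proof}
By \eqref{eq_coarea} there are $t_j\to-\infty$ with $\int_{M_{t_j}\cap B_j}H\to 0$. Every $x\in\partial\Omega\cap Q$ is a limit of points of $M_{t_j}$. The profile curves through these points solve \eqref{eq_ode}, with $\iota=0$, up to an error that tends to zero in $L^1_{\mathrm{loc}}$. So they subconverge in $C^1_{\mathrm{loc}}$ to a minimal curve through $x$, which lies in $\partial\Omega$. Limits taken along a common subsequence do not cross, so they are equal or disjoint.

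If two curves do not cover $\partial\Omega\cap Q$, we thus find three disjoint ends in $\partial\Omega$. Choose $R$ so that they are graphs over $\{\rho\geq R\}$ and $K_0\subset B_R$. Let $T\subset\{|x|>R\}$ be the region between the outer two. Since the middle end lies in $\overline\Omega$, for $t\ll 0$ the set $K_t$ meets $T\cap\{|x|>4R\}$. It is connected and avoids the outer ends. Hence $M_t\cap T$ meets every sphere $\partial B_\rho$ with $R<\rho<4R$, and its area in $B_{3R}\setminus B_{2R}$ is bounded below independently of $t$.

Let $\eta$ be a smooth function that vanishes near $[0,R]$ and increases to $1$, with $\eta'>0$ on $[2R,3R]$. The vector field $X=\eta(|x|)|x|^{-n}x$ satisfies
\[
\Div_{M_t}X=\eta'\frac{|x^\top|^2}{|x|^{n+1}}+n\eta\frac{|x^\perp|^2}{|x|^{n+2}} .
\]
This is nonnegative, and bounded below by a positive constant on $B_{3R}\setminus B_{2R}$. Since $M_t$ is compact, the first variation formula gives
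\[
\int_{M_t\cap T}|x|^{1-n}H\geq\int_{M_t\cap T}\Div_{M_t}X\geq c>0\qquad\text{for all }t\ll 0.
\]
Integrating in time and using \eqref{eq_coarea}, we contradict Lemma \ref{lem_channel}. This proves the first assertion.

Let $\Gamma_i$ be the hypersurfaces generated by these curves. Apply \eqref{eq_cal} to $\phi 1_\Omega$, multiplied by cutoff functions at distance $\eps$ from the $\Gamma_i$ and at distance $\delta$ from the two axes. The axes have codimension at least two. So letting $\eps\to 0$ and then $\delta\to 0$, we obtain
\[
\int_{M_t}\phi\leq\int_{\R^{n+1}\setminus K_t}|\nabla\phi|+2\sum_i\int_{\Gamma_i}\phi .
\]
This implies the remaining assertions.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proposition}[blowdown near a boundary curve]\label{prop_symblow}
If $\partial\Omega\cap Q\neq\emptyset$, then along every blowdown sequence a subsequence of $K_t^j$ converges to $\Sigma$, and $M_t^j$ converges smoothly, with finitely many sheets, on $(\Sigma\setminus\{0\})\times(-\infty,0)$.
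\end{proposition}

\begin{proof}
By Proposition \ref{prop_boundary} and the monotonicity formula, we can pass to a nonzero blowdown $\sqrt{|t|}\,V$. Moreover, we can arrange that for almost every $t<0$ we have $H-\langle x,\nu\rangle/(2|t|)\to 0$ in $L^2_{\mathrm{loc}}(M^j_t)$. At such a \emph{good} time the profile curves converge, locally in $Q$, to finitely many arcs in the $C^1$ sense. So $\spt V\cap Q$ has locally finite length, and consists of maximal solutions of \eqref{eq_ode} with $\iota=1$. On each of them $\sin\psi$ does not change sign, because $H\geq 0$. None of them crosses the ray $\{\varphi=\varphi_0\}$, because $M_t$ avoids an end that is asymptotic to this ray.

Suppose that one of these curves is not the ray. Then it is disjoint from the ray, say $\varphi<\varphi_0$, and so $m'>0$ on it. At a zero of $\sin\psi$ we would have $\dot\psi\neq 0$, so there is none. We orient the curve so that $0<\psi<\pi$. Then $\varphi$ increases to a limit, the solution exists for all positive parameter values, and $\int^\infty\sin\psi<\infty$. By local finiteness of length, $\rho\to 0$ or $\rho\to\infty$.

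If $\rho\to 0$, then eventually $\dot\psi<0$ whenever $\psi\geq\pi/2$. Since $\sin\psi$ is integrable, $\psi$ leaves $[\pi/2,\pi)$, and it cannot return. So $\rho$ eventually increases, a contradiction. If $\rho\to\infty$, then eventually $\dot\psi>0$ whenever $\psi\leq\pi/2$. By the same argument $\rho$ eventually decreases, again a contradiction.

The axes carry no mass, so $V=\theta|\Sigma|$ for an integer $\theta\geq 1$. By \eqref{eq_inradius} we have $K_t^j\to\Sigma$. Now fix a compact piece of the ray and two good times $t_0<t_1$. Near this piece, both $K_{t_0}^j$ and $K_{t_1}^j$ consist of $\theta/2$ thin layers between $C^1$-small graphs. If $E$ is a layer at time $t_0$ and $\phi\geq 0$ is a cutoff function, then the divergence theorem gives
\[
\int_{M^j_{t_1}\cap E}\phi\leq\int_{M^j_{t_0}\cap E}\phi+\int_E|\nabla\phi|=2\int_\Sigma\phi+o(1).
\]
So $E$ contains at most one layer at time $t_1$, and by counting exactly one. Hence $K_{t_0}^j\setminus K_{t_1}^j$ consists of $\theta$ strips. For $t_0<t<t_1$ they split $M_t^j$ into $\theta$ separate flows, each of which meets all short normal segments through the piece. Each therefore converges with multiplicity one, and hence smoothly. This proves the proposition.
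\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_sym}]
By Propositions \ref{prop_boundary}, \ref{prop_symblow} and \ref{prop_cone}, the set $\partial\Omega\cap Q$ is empty. So the flow is outward minimizing. The region between two parallel hyperplanes is not symmetric, so the flow is noncollapsed by Theorem \ref{thm_dich}. It is thus a round sphere or an ancient oval, and Theorem \ref{thm_DH} applies.
\end{proof}

\section{Nonconvex entire flows}\label{sec_example}

In this last section, we prove Theorem \ref{thm_example}. Taking products with $\R^{n-7}$, it suffices to treat $n=7$. The domains $K_t=\{(x',x'')\in\R^4\times\R^4:|x''|\leq f(|x'|,t)\}$ move by mean curvature flow if
\begin{equation}\label{eq_profile}
f_t=\mathcal Q(f):=\frac{f_{rr}}{1+f_r^2}+\frac3rf_r-\frac3f .
\end{equation}
The speed $q=-f_t$ has the sign of $H$, and solves
\[
q_t=\mathcal L_fq:=\Big(\frac{q_r}{1+f_r^2}\Big)_r+\frac3rq_r+\frac{3}{f^2}q .
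\]

Let $g$ be the solution of $\mathcal Q(g)=0$ with $g(0)=1$ and $g'(0)=0$. It is well known \cite{BDG,Vel} that the dilations $g_\rho(r)=\rho g(r/\rho)$ foliate one side of the Simons cone, and that $g(\xi)=\xi+c\xi^{-2}+O(\xi^{-3})$ for some $c>0$. This expansion can be differentiated. Writing $\langle\xi\rangle=(1+\xi^2)^{1/2}$, the function $J=g-\xi g'$ thus satisfies
\begin{equation}\label{eq_J}
\mathcal L_gJ=0,\qquad C^{-1}\langle\xi\rangle^{-2}\leq J\leq C\langle\xi\rangle^{-2},\qquad|2J+\xi J'|\leq C\langle\xi\rangle^{-3}.
\end{equation}

Set $\|y\|_a=\sup\langle\xi\rangle^a(|y|+\langle\xi\rangle|y'|+\langle\xi\rangle^2|y''|)$. The equation $\mathcal L_gy=h$, with $y(0)=y'(0)=0$, can be written as
\[
\big(pJ^2(y/J)'\big)'=p(1+g'^2)Jh,
\]
where the integrating factor $p$ is comparable to $\xi^3\langle\xi\rangle^3$. Integrating twice, we obtain
\begin{equation}\label{eq_lin}
\|y\|_0\leq C\sup\langle\xi\rangle^2|h|,\qquad\|y\|_2\leq C\sup\langle\xi\rangle^{9/2}|h|,
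\end{equation}
also when all suprema are taken over an interval $[0,\xi_0]$. In particular, there is a function $P$ with $\mathcal L_gP=-\langle\xi\rangle^{-9/2}$ and $\|P\|_2<\infty$.

For large $\ell$, we solve \eqref{eq_profile} with initial data $g_\ell-1$, viewing $f$ as a radial function on $\R^4$. We set $\rho(t)=f(0,t)$ and $\xi=r/\rho$. Initially $q=3/(g_\ell(g_\ell-1))$, so
\begin{equation}\label{eq_boot}
\Lambda^{-1}\leq(\rho^2+r^2)\,q\leq\Lambda
\end{equation}
holds at the initial time with a universal constant $\Lambda$.

\begin{proposition}[speed estimate]\label{prop_speed}
There is a universal constant $\Lambda_0$, and for every $\Lambda$ there is $L=L(\Lambda)$, with the following significance. As long as $\rho\geq L$ and \eqref{eq_boot} holds, we have
\begin{equation}\label{eq_close}
\big\|\rho^{-1}f(\rho\,\cdot,t)-g\big\|_0\leq C\Lambda/\rho,
\end{equation}
and \eqref{eq_boot} holds with $\Lambda_0$ in place of $\Lambda$.
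\end{proposition}

\begin{proof}
At a fixed time, $e(\xi)=\rho^{-1}f(\rho\xi,t)-g(\xi)$ satisfies $e(0)=e'(0)=0$. On any interval $[0,\xi_0]$ on which $\|e\|_0$ is small, the equation $\mathcal Q(f)=-q$ gives
\[
|\mathcal L_ge|\leq\Lambda\rho^{-1}\langle\xi\rangle^{-2}+C\|e\|_0^2\langle\xi\rangle^{-3}.
\]
So \eqref{eq_lin} and continuity in $\xi_0$ yield \eqref{eq_close}, provided that $L$ is large. Now consider
\[
\Phi^\pm=\rho^{-2}\Big[(1\pm\rho^{-1/4})J(\xi)\pm\rho^{-1/2}P(\xi)\Big].
\]
For large $L$, these functions are comparable to $(\rho^2+r^2)^{-1}$ with universal constants. In the following, $c,C>0$ may depend on $\Lambda$. By construction and \eqref{eq_close},
\[
\mp\mathcal L_{g_\rho}\Phi^\pm=\rho^{-9/2}\langle\xi\rangle^{-9/2},\qquad|(\mathcal L_f-\mathcal L_{g_\rho})\Phi^\pm|\leq C\rho^{-5}\langle\xi\rangle^{-5}.
\]
By \eqref{eq_boot} we have $\Lambda^{-1}\leq-\rho^2\rho_t\leq\Lambda$. Differentiating first the factor $1\pm\rho^{-1/4}$, then $\rho^{-2}J$, and then $\rho^{-5/2}P$, and using \eqref{eq_J}, we get
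\[
\pm\partial_t\Phi^\pm\geq c\rho^{-21/4}\langle\xi\rangle^{-2}-C\rho^{-5}\langle\xi\rangle^{-3}-C\rho^{-11/2}\langle\xi\rangle^{-2}.
\]
The last term is absorbed by the first. Moreover, by Young's inequality with weights $\frac25$ and $\frac35$,
\[
\rho^{-9/2}\langle\xi\rangle^{-9/2}+\rho^{-21/4}\langle\xi\rangle^{-2}\geq\rho^{-5+1/20}\langle\xi\rangle^{-3}.
\]
Hence $\pm(\partial_t-\mathcal L_f)\Phi^\pm\geq 0$ for large $L$. The functions $q$ and $\Phi^\pm$ and the coefficients of $\mathcal L_f$, as an operator on $\R^4$, are bounded. So the maximum principle preserves the initial inequalities $C_1^{-1}\Phi^-\leq q\leq C_1\Phi^+$, where $C_1$ is universal. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_example}]
Fix $\Lambda=2\Lambda_0$ and the corresponding $L$. Comparison with multiples of $e^{\pm C(t-t_0)}(\rho(t_0)^2+r^2)^{-1}$ shows that \eqref{eq_boot} persists for a short time after any time $t_0$ at which it holds with $\Lambda_0$. Moreover, \eqref{eq_close} bounds $f_r$, $f_{rr}$ and $1/f$. So by Proposition \ref{prop_speed} the solution exists, and satisfies \eqref{eq_boot} and \eqref{eq_close}, until $\rho=L$. We shift time so that this happens at $t=0$. Then
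\[
3\Lambda^{-1}|t|\leq\rho(t)^3-L^3\leq 3\Lambda|t| .
\]
In particular, the initial time tends to $-\infty$ as $\ell\to\infty$. By interior estimates, a subsequence converges to a smooth ancient solution that satisfies the same bounds.

This flow has $H>0$ by \eqref{eq_boot}. By \eqref{eq_close} we have $|f-g_\rho|\leq C\Lambda$. Since $\rho\to\infty$ as $t\to-\infty$, the flow is entire, and since $\rho=o(\sqrt{|t|})$, its blowdown is the Simons cone with multiplicity one. Finally, for large $r$ we have $f(r,t)>f(0,t)$. So for $|x'|=r$ and $|x''|=f(r,t)$ the domain $K_t$ contains the points $(\pm x',x'')$, but not their midpoint. Hence it is not convex, which completes the proof.
\end{proof}

\end{document}
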